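\documentclass[10pt,a4paper]{amsart}
\usepackage[hidelinks]{hyperref}
\usepackage{amssymb,amsthm}

\title[Cubic fourfolds of discriminant 44]{On the Fourier--Mukai partner of \\ a cubic fourfold of discriminant 44}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand \cA {\mathcal A}
\newcommand \cB {\mathcal B}
\newcommand \cC {\mathcal C}
\newcommand \cG {\mathcal G}
\newcommand \cO {\mathcal O}
\newcommand \CC {\mathbb C}
\newcommand \DD {\mathbb D}
\newcommand \PP {\mathbb P}
\newcommand \RR {\mathbb R}
\newcommand \ZZ {\mathbb Z}
\newcommand \tH {\widetilde H}
\DeclareMathOperator \Hom {Hom}
\DeclareMathOperator \Ext {Ext}
\DeclareMathOperator \ext {ext}
\DeclareMathOperator \Sym {Sym}
\DeclareMathOperator \ch {ch}
\DeclareMathOperator \td {td}

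\begin{document}

\begin{abstract}
A very general cubic fourfold $Y$ of discriminant 44 shares its K3 category with exactly one other cubic $Y'$. We prove that $Y\times\PP^8$ and $Y'\times\PP^8$ are birational, which is the stable form of Huybrechts' conjecture for these cubics. The points of $Y$ behave like self-dual bundles of rank 2 on a curve, and Hecke modifications along two spherical objects turn them into points of $Y'$. As a consequence we obtain a new 18-dimensional family of stably rational cubic fourfolds.
\end{abstract}

\maketitle

\section*{Introduction}

Kuznetsov \cite{kuz} attached to every smooth complex cubic fourfold $Y$ a K3 category $\cA_Y$. Two cubics are called Fourier--Mukai partners if there is a Fourier--Mukai equivalence between their K3 categories. Huybrechts showed that a cubic has finitely many partners, and that a very general one has no partner but itself \cite{huy}. He conjectured that partners are birational; see \cite[\S3]{ms}. The largest families on which this has any content are Hassett's divisors $\cC_d$ of special cubics of discriminant $d$ \cite{has_special}.

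Fan and Lai \cite{fl} proved the conjecture for a very general member of $\cC_{20}$, using the Cremona transformation of $\PP^5$ defined by a Veronese surface. Examples in higher codimension were given by Brooke, Frei and Marquand \cite{bfm}. We know of no other Hassett divisor whose very general member has been shown to be birational, or even stably birational, to a partner different from itself. Here we consider $\cC_{44}$, whose general member contains a Fano-embedded Enriques surface \cite{nuer}. A very general cubic in $\cC_{44}$ has exactly two partners, counting itself \cite[\S2]{fl}.

\begin{theorem*}
Let $Y$ be a very general cubic fourfold of discriminant $44$, and let $Y'\not\cong Y$ be its Fourier--Mukai partner. Then $Y\times\PP^8$ is birational to $Y'\times\PP^8$.
\end{theorem*}

\begin{corollary*}
There is an $18$-dimensional component of $\cC_{44}\cap\cC_{50}$ whose very general member $X$ lies on no divisor $\cC_d$ with $d<44$, and for which $X\times\PP^8$ is rational.
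\end{corollary*}

\noindent The theorem settles the conjecture for these cubics up to stabilization only: we do not know whether $Y$ and $Y'$ are themselves birational. It contrasts with Voisin's result that a very general cubic threefold is stably birational to no other smooth cubic threefold \cite{voi}. As for the corollary, the rational cubic fourfolds constructed in \cite{has_rat,ahtv,rs1,rs2,fl} all lie on divisors $\cC_d$ with $d\le 42$.

In Section \ref{sec1} we regard the points of $Y$ as objects of $\cA_Y$, following Addington and Lehn \cite{al}. Li, Pertusi and Zhao \cite{lpz} showed that these objects are stable, and that their moduli space is the symplectic eightfold of \cite{llsvs}. We prove that the stability condition is preserved by derived duality, and deform it to one which looks like slope stability on a curve. The points of $Y$ then have rank 2 and degree 0, and there are two spherical objects $S[1]$ and $S'[1]$ of rank 0, exchanged by the duality.

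In Section \ref{sec2} we show that the maps from $S$ to a point of $Y$ form an 8-dimensional space carrying six alternating forms. The dimension estimates are in the spirit of Markman's Brill--Noether theory on K3 surfaces \cite{mar_bn}.

In Section \ref{sec3} we modify a point of $Y$ along a plane which is isotropic for all six forms. This is an analogue of the Hecke modifications of Narasimhan and Ramanan \cite{nr}, and an instance of sublagrangian reduction as in \cite{bal}. The result is again self-dual, and the main point is that in general it is stable.

In Section \ref{sec4} we identify the moduli space of the modified objects with the eightfold of $Y'$. Flapan, Macr\`i, O'Grady and Sacc\`a \cite{fmos1,fmos2} have described the fixed locus of its involution, and their result forces our objects to be points of $Y'$. The theorem then follows by counting dimensions, and the corollary by specializing $Y$ into $\cC_{42}$.

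\section{A self-dual stability condition} \label{sec1}

Let $Y\in\cC_{44}$ be very general, so that $H^{2,2}(Y,\ZZ)$ has rank 2 and $Y$ contains no plane. We realize its K3 category as the quotient
\[ \cA=D^b(Y)/\langle \cO_Y(-1),\cO_Y,\cO_Y(1)\rangle. \]
A complex on $Y$ and its image in $\cA$ get the same name, and $\Hom$ and $\Ext$ are taken in $\cA$. We write $\hom$ and $\ext$ for their dimensions. The Serre functor of $\cA$ is $[2]$. Let $\tH(\cA)$ be the Mukai lattice of \cite{at}, and $N$ its algebraic part, on which the pairing is $(v,w)=-\chi(v,w)$. Then $N$ has signature $(2,1)$ and discriminant 44.

For a line $\ell\subset Y$ and a point $y\in Y$ put
\[ \alpha=[\cO_\ell(1)],\qquad \beta=[\cO_\ell[1]],\qquad u=\alpha+\beta=[\cO_y],\qquad \lambda=\alpha-\beta. \]
We have $\alpha^2=\beta^2=2$ and $(\alpha,\beta)=1$. These two classes span the usual sublattice $A_2$, whose orthogonal complement in $\tH(\cA)$ is the primitive cohomology of $Y$. For any class $w$, the lattice $A_2+\ZZ w$ has discriminant
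\begin{equation} \label{eq:disc}
\tfrac12\bigl(3(w,\lambda)^2+(w,u)^2\bigr)-3w^2.
\end{equation}
Since 3 does not divide 44, a generator $r$ of $N/A_2$ gives a non-zero element of $A_2^*/A_2$. Changing its sign and adding an element of $A_2$, we can arrange that $(r,\lambda)=0$ and $(r,u)=-8$, and then $r^2=-4$ by \eqref{eq:disc}. The class $c=u-2r$ has square 22 and is orthogonal to $r$ and $\lambda$. We write
\[ (\rho,m,d):=\tfrac{\rho}{2}\,c+m\,r-\tfrac d2\,\lambda, \]
and call $\rho$ the \emph{rank} and $d$ the \emph{degree}. Thus $N$ consists of the triples of integers with $\rho\equiv d \pmod 2$, and
\[ (\rho,m,d)^2=\tfrac12(11\rho^2+d^2)-4m^2,\quad \alpha=(1,1,-1),\quad \beta=(1,1,1),\quad u=(2,2,0). \]

The functor $\DD=R\mathcal Hom(-,\cO_Y)[4]$ preserves the subcategory by which we have divided, so it descends to a duality of $\cA$. It satisfies $\DD\cO_y\cong\cO_y$ and $\DD(\cO_\ell(1))\cong\cO_\ell[1]$, and it acts trivially on primitive cohomology. Hence it acts on $\tH(\cA)$ as the reflection in $\lambda$, taking $(\rho,m,d)$ to $(\rho,m,-d)$.

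We use the following results.
\begin{enumerate}
\item[(i)] There is a stability condition $\sigma_0$ on $\cA$ whose central charge is the orthogonal projection to $A_2\otimes\RR$ followed by an isomorphism with $\CC$. Consider a path of central charges $(-,a_t)+i(-,b_t)$ starting at that of $\sigma_0$. If $a_t,b_t\in N\otimes\RR$ always span a positive definite plane orthogonal to no $(-2)$-class of $N$, then the path lifts uniquely to a path of stability conditions starting at $\sigma_0$ \cite[\S9]{blms}.
\item[(ii)] Fix a stability condition in the connected component of $\sigma_0$, with central charge $Z$, and a primitive class $w\in N$ with $w^2\ge-2$. Then there are semistable objects of class $w$. If all of them are stable and $w^2>0$, their moduli space $M(w)$ is a projective holomorphic symplectic manifold of $\mathrm{K3}^{[n]}$-type and dimension $w^2+2$. There is a Hodge isometry $\theta\colon w^\perp\to H^2(M(w),\ZZ)$ which identifies $\tH(\cA)$ with Markman's extension of $H^2$, and the class dual to $\operatorname{Im}(Z/Z(w))$ is ample up to sign \cite[\S\S21, 29]{blmnps}.
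\item[(iii)] The objects $\cO_\ell$ and $\cO_y$ are $\sigma_0$-stable and pairwise non-isomorphic, and $M_{\sigma_0}(u)$ is the eightfold of \cite{llsvs}. This is \cite[Thms.~1.1, 1.2]{lpz}, combined with the identification of $\cO_y$ with a shift of the object attached to a non-Cohen--Macaulay twisted cubic \cite[Lem.~1, Prop.~2]{al}.
\end{enumerate}
We also use throughout that the class of a stable object has square at least $-2$. The first lemma is a standard lattice point argument.

\begin{lemma} \label{lem:extension}
Fix a stability condition with the same central charge as $\sigma_0$. Let $P$ and $Q$ be stable, with phases $\varphi(P)<\varphi(Q)<\varphi(P)+1$. Suppose that $[P],[Q]$ is a basis of $A_2$, and that $[P]$, $[Q]$ and $[P]+[Q]$ have square at most $6$. Then every non-split extension $P\to G\to Q$ is stable.
\end{lemma}
\begin{proof}
The stable factors of $G$ have phases in $[\varphi(P),\varphi(Q)]$, so the projections of their classes to $A_2\otimes\RR$ lie in the parallelogram spanned by $[P]$ and $[Q]$, and have square at most 6. But if $w\in N\setminus A_2$ and $w^2\ge-2$ then the projection of $w$ has square at least $\frac{44}3-2$. So the classes of the factors lie in $A_2$, and are vertices of the parallelogram. If $G$ is not stable, its first Harder--Narasimhan factor is therefore stable of class $[Q]$ and phase $\varphi(Q)$. It has no maps to $P$, so it maps isomorphically to $Q$ and splits the extension.
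\end{proof}

\begin{proposition} \label{prop:stability}
The component of $\sigma_0$ contains a stability condition $\sigma$ with central charge $Z(\rho,m,d)=-d+i\rho$ such that:
\begin{enumerate}
\item[(a)] $\DD$ takes stable objects of phase $\varphi$ to stable objects of phase $1-\varphi$.
\item[(b)] The objects $\cO_\ell(1)$, $\cO_y$ and $\cO_\ell[1]$ are stable with phases in $(0,1)$.
\item[(c)] Every semistable object of class $(2,m,0)$ is stable.
\end{enumerate}
\end{proposition}
\begin{proof}
Step 1. We find some more $\sigma_0$-stable objects. For $y\in\ell$ there is a triangle $\cO_\ell\to\cO_\ell(1)\to\cO_y$. Choose $y$ so that $\cO_y$ is not one of the finitely many Harder--Narasimhan factors of $\cO_\ell(1)$. Then $\varphi(\cO_\ell)<\varphi(\cO_y)$ and the triangle does not split, so $\varphi(\cO_y)<\varphi(\cO_\ell)+1$. By Lemma \ref{lem:extension}, $\cO_\ell(1)$ is stable. Using the action of $\widetilde{\mathrm{GL}}{}_2^+(\RR)$ we may now assume that the central charge of $\sigma_0$ is
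\[ (-,\lambda)/\sqrt2+i(-,u)/\sqrt6, \]
which is an isometry on $A_2\otimes\RR$, and that $\cO_\ell(1)$, $\cO_y$ and $\cO_\ell[1]$ have phases $\frac13$, $\frac12$ and $\frac23$.

Let $\ell\ne\ell'$ meet at $y$. The composition $\cO_\ell(1)\to\cO_y\to\cO_{\ell'}[1]$ is non-zero, as otherwise the first map would lift to an isomorphism $\cO_\ell(1)\to\cO_{\ell'}(1)$. By Lemma \ref{lem:extension} its cone is stable of phase 1.

Step 2. We show that $\sigma_0$ satisfies (a). Let $\sigma_0'$ be the stability condition whose semistable objects of phase $\varphi$ are the duals of the $\sigma_0$-semistable objects of phase $1-\varphi$. It has the same central charge as $\sigma_0$. The objects $\cO_\ell(1)$ and $\cO_\ell[1]$ are $\sigma_0'$-stable with the same phases as before, and hence so is the cone above. Taking shifts, we get for every $\psi\in\frac13\ZZ$ an object $Q_\psi$ with class in $A_2$ which is stable of phase $\psi$ for both conditions.

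Let $E$ be $\sigma_0$-semistable of phase $\varphi$, and let $E^+\to E$ be its first Harder--Narasimhan factor for $\sigma_0'$, of phase $\varphi^+$. Choose $\psi$ with $\varphi^+-\frac56\le\psi<\varphi^+-\frac12$. The central charges of $Q_\psi$ and $E^+$ form an obtuse angle, so $\chi(Q_\psi,E^+)>0$. By the phases and Serre duality, $\Ext^i(Q_\psi,E^+)=0$ for $i\ne0,1$, so $\Hom(Q_\psi,E^+)\ne0$. This group injects into $\Hom(Q_\psi,E)$ because $\psi>\varphi^+-1$. Hence $\psi\le\varphi$, and $\varphi^+\le\varphi+\frac56$. Dually, the last factor has phase at least $\varphi-\frac56$. Thus the two slicings are at distance less than 1, and $\sigma_0'=\sigma_0$ by \cite[Lems.~6.1, 6.4]{bri}.

Step 3. Rescale the two axes and consider the central charges
\[ Z_t=(-,\lambda)+\tfrac{i}{11}(-,u-2tr),\qquad 0\le t\le1, \]
so that $Z_1=Z$. The class $u-2tr$ lies in $\lambda^\perp$ and has positive square. The lattice $N\cap\lambda^\perp$ consists of the classes $(2a,m,0)$, of square $22a^2-4m^2$. This form is anisotropic, and reduction modulo 11 shows that it does not represent $-2$. So by (i) we get a path $\sigma_t$, and by uniqueness of the lift every $\sigma_t$ satisfies (a).

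The stable factors of a $\sigma_t$-semistable object of class $(2,m,0)$ lie in $\lambda^\perp$, so they have positive square. They pair positively with $u-2tr$, hence with $c$, so each has rank at least 2. Thus there is only one factor. The same is true for a semistable object of degree $\pm1$, since the degrees of its factors are non-zero integers of the same sign. As stability is open and semistability is closed, the objects in (b) remain stable along the path, and their central charges stay in the upper half plane. We take $\sigma=\sigma_1$.
\end{proof}

\section{Maps from a spherical object} \label{sec2}

From now on stability refers to $\sigma$, and $\cB$ is the heart of objects with phases in $(0,1]$. An object of $\cB$ is called \emph{torsion} if it has rank 0, and \emph{torsion-free} if it has no non-zero torsion subobject. A torsion-free object of rank 1 is stable, so its class $(1,m,d)$ satisfies
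\begin{equation} \label{eq:bound}
8m^2\le d^2+15.
\end{equation}

Torsion objects have even degree, so by (ii) there is a stable object $S$ of phase 0 and class $(0,1,-2)$. It is spherical, and so is $S':=(\DD S)[-1]$, which has phase 0 and class $(0,-1,-2)$. Then
\[ S[1]=\DD S' \qquad\text{and}\qquad S'[1]=\DD S \]
are non-isomorphic simple objects of $\cB$. It follows that $\Ext^i(S,\DD S)=0$ for $i\ne0$, and $\hom(S,\DD S)=6$.

If $E$ is torsion-free of class $(\rho,m,d)$ then $\Ext^i(S,E)=0$ for $i\neq0,1$, and $\chi(S,E)=4m+d$. For a $k$-dimensional subspace $V\subset\Hom(S,E)$, let $E_V$ be the cone of the evaluation map $S\otimes V\to E$. It fits into an exact sequence
\[ 0\to E\to E_V\to S[1]\otimes V\to0 \]
and has class $(\rho,m-k,d+2k)$. It is torsion-free, because the sequence splits over no copy of $S[1]$. Since $\Ext^1(S,S)=0$ we have $\Hom(S,E_V)=\Hom(S,E)/V$, and by Serre duality an exact sequence
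\begin{equation} \label{eq:quotients}
0\to V^*\to\Hom(E_V,S[1])\to\Ext^1(S,E)^*\to0.
\end{equation}
We use the same notation for subspaces of $\Hom(S',E)$.

\begin{lemma} \label{lem:sections} \
\begin{enumerate}
\item[(a)] If $G$ is torsion-free of class $(1,1,d)$ with $d=-3,-1,1,3$, then $\hom(S,G)$ is at most $2,3,5,7$ respectively.
\item[(b)] If $E\in\cB$ is stable of class $(2,2,0)$, then $\hom(S,E)=8$ and $\Ext^1(S,E)=0$.
\end{enumerate}
The same holds for $S'$ and the classes $(1,-1,d)$ and $(2,-2,0)$.
\end{lemma}
\begin{proof}
(a) Otherwise some $G_V$ would have class $(1,-2,3)$, $(1,-3,7)$, $(1,-5,13)$ or $(1,-7,19)$, contradicting \eqref{eq:bound}.

(b) As $\chi(S,E)=8$, we must exclude a subspace $V$ of dimension 9. The class $(2,-7,18)$ of $E_V$ would have square $-12$, so $E_V$ would not be stable. It would then have a subobject $G$ of class $(1,m,d)$ with $d\ge9$, with torsion-free quotient of class $(1,-7-m,18-d)$. The intersection $G\cap E$ has class $(1,m+j,d-2j)$ for some $j\le9$, and it has negative degree, so $d\le17$. For $d=9,11,13,15$, the inequality \eqref{eq:bound} bounds the pair $(|m|,|7+m|)$ by $(3,3)$, $(4,2)$, $(4,2)$, $(5,1)$, which is absurd. For $d=17$ it gives $m=-6$. But then $j=9$, and $G\cap E$ has class $(1,3,-1)$, again contradicting \eqref{eq:bound}.

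For $S'$, change the sign of $m$ throughout.
\end{proof}

For $y\in Y$ choose an isomorphism $\cO_y\cong\DD\cO_y$, which is unique up to a scalar, and consider the bilinear map
\[ \omega\colon\Hom(S,\cO_y)\times\Hom(S,\cO_y)\to\Hom(S,\DD S),\qquad \omega(v,w)=\DD v\circ w. \]

\begin{lemma} \label{lem:alternating}
The map $\omega$ is alternating.
\end{lemma}
\begin{proof}
Represent $S$ by a complex in ${}^\perp\langle\cO_Y(-1),\cO_Y,\cO_Y(1)\rangle$, so that maps out of $S$ can be computed on $Y$, and let $\cG=R\mathcal Hom(S,\cO_Y)$. Then the only cohomology of $\cG\otimes\cG$ is $H^4(\cG\otimes\cG)=\Hom(S,\DD S)=\CC^6$. The self-duality of $\cO_y$ is given by the multiplication $\cO_y\otimes^L\cO_y\to\cO_y$ followed by a non-zero map $\cO_y\to\cO_Y[4]$. Since multiplication is commutative, $\omega(v,v)$ lies in the direct summand $H^4(\Sym^2\cG)$. The dimension of this summand is
\[ \chi(\Sym^2\cG)=\tfrac12\bigl(6+\chi(\psi^2\cG)\bigr), \]
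where $\psi^2$ is the Adams operation.

From $\chi(S,\cO_y)=8$ and $\chi(S,\cO_\ell(1))=3$ we get that $\cG$ has rank 8 as a complex on $Y$, and $c_1(\cG)=-13h$, where $h$ is the hyperplane class. The conditions $\chi(\cG(j))=0$ for $j=-1,0,1$ then give
\[ \ch(\cG)=8-13h+\tfrac{53}6h^2-\tfrac{17}6h^3+\tfrac7{24}h^4 \]
modulo primitive cohomology, which does not contribute to Riemann--Roch. The numbers $8\int_Y h^k\td(Y)$ for $k=0,\dots,4$ are $8,18,30,36,24$. Hence
\[ 8\chi(\psi^2\cG)=64-2\cdot234+4\cdot265-8\cdot102+16\cdot7=-48, \]
and $H^4(\Sym^2\cG)=0$.
\end{proof}

For a non-zero $v\in\Hom(S,\cO_y)$, the subspace $v^\perp=\ker\omega(v,-)$ contains $v$ and has dimension at least $8-6=2$. We need an upper bound for general $v$, and we get it by looking at a very special one.

\begin{lemma} \label{lem:special}
There is a pair $(y,v)$ with $\dim v^\perp=3$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:sections}(a), every $G\in M(\alpha)$ has $\hom(S,G)=3$ and $\Ext^1(S,G)=0$. Let $P\to M(\alpha)$ be the $\PP^2$-bundle of lines $L\subset\Hom(S,G)$. Taking $G_L$ gives a morphism $P\to M(1,0,1)$, which is injective by \eqref{eq:quotients}. In the same way $S'$ gives a $\PP^2$-bundle $P'\to M(1,-1,-1)$ and an injective morphism $P'\to M(1,0,1)$. The image of $P'$ consists of the objects with a non-zero map to $S'[1]=\DD S$.

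Both $P$ and $P'$ are smooth, projective and irreducible of dimension 6. Suppose that their images coincide. Then $P\cong P'$, and as the two bases are not uniruled, this isomorphism takes a general fiber to a fiber. Now for $w\in(1,0,1)^\perp$ the degree of $\theta(w)$ on a line in a fiber is, up to sign, $(w,[S])$ for $P$ and $(w,[S'])$ for $P'$. So one of $[S]\pm[S']$ would be proportional to $(1,0,1)$, which is false.

Hence there is a point $(G,L)\in P$ with $\Hom(G_L,\DD S)=0$. In other words, if $v_0$ spans $L$ then composition with $v_0$ is injective on $\Hom(G,\DD S)$. The objects $\cO_\ell(1)$ are pairwise non-isomorphic, so they fill out the fourfold $M(\alpha)$, and $G=\cO_\ell(1)$ for some $\ell$. Take $y\in\ell$, consider the exact sequence
\[ 0\to G\to\cO_y\to\DD G\to0 \]
in $\cB$, and let $v\in\Hom(S,\cO_y)$ be the image of $v_0$. Duality identifies $v^\perp$ with the space of maps $\cO_y\to\DD S$ that kill $v$. These are the maps that vanish on $G$, so $v^\perp\cong\Hom(\DD G,\DD S)\cong\Hom(S,G)$.
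\end{proof}

\section{Hecke modifications} \label{sec3}

By Lemma \ref{lem:sections}(b) the spaces $\Hom(S,\cO_y)$ form a vector bundle of rank 8 on $Y$. By Lemma \ref{lem:special} and semicontinuity, a general line $L$ in a general fiber has
\[ \dim L^\perp=2+e \qquad\text{with } e\in\{0,1\}. \]
We will not need to know which value occurs. Let $B$ be the variety of triples $(y,L,U)$, where $L\subset\Hom(S,\cO_y)$ is a line with $\dim L^\perp=2+e$ and $U$ is a plane with $L\subset U\subset L^\perp$. Then $B$ is birational to $Y\times\PP^{7+e}$; in particular it is unirational of dimension $11+e$. By Lemma \ref{lem:alternating}, both $L$ and $U$ are isotropic for $\omega$.

Write $E=\cO_y$, and let $V\subset\Hom(S,E)$ be any isotropic subspace. The dual of the evaluation map is a map $E\to\DD S\otimes V^*$. It is surjective because $\DD S$ is simple, and its kernel $K_V$ is isomorphic to $\DD(E_V)$. Since $V$ is isotropic it extends to $E_V$, and since $\Hom(S[1],\DD S)=0$ the extension is unique. Let $H_V$ be the kernel of the extension. It is torsion-free, and there are exact sequences
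\begin{gather}
0\to H_V\to E_V\to S'[1]\otimes V^*\to0, \label{eq:up} \\
0\to K_V\to H_V\to S[1]\otimes V\to0. \label{eq:down}
\end{gather}

\begin{lemma} \label{lem:selfdual}
There is an isomorphism $H_V\cong\DD H_V$ which identifies the surjection in \eqref{eq:down} with the dual of the connecting map $S'\otimes V^*\to H_V$ of \eqref{eq:up}, up to a scalar.
\end{lemma}
\begin{proof}
The sequence \eqref{eq:down} and the dual of \eqref{eq:up} give triangles
\[ S\otimes V\to K_V\to H_V \qquad\text{and}\qquad S\otimes V\to K_V\to\DD H_V. \]
In both of them the first map lifts the evaluation map $S\otimes V\to E$, up to a non-zero scalar. Such a lift is unique because $\Hom(S,S')=0$. So the two triangles are isomorphic.
\end{proof}

Now let $b=(y,L,U)\in B$. The object $F:=E_U$ has two surjections
\[ p\colon F\to S[1]\otimes U,\qquad q\colon F\to S'[1]\otimes U^*, \]
with kernels $E$ and $E':=H_U$. The class of $E'$ is $u':=(2,-2,0)$. As $F$ is torsion-free, the connecting map of \eqref{eq:up} embeds $U^*$ as a plane $U'\subset\Hom(S',E')$, and $F=E'_{U'}$. Let $L'\subset U'$ be the annihilator of $L$. We call $(E',L',U')$ the \emph{modification} of $b$.

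\begin{lemma} \label{lem:recover}
Let $(E',L',U')$ be the modification of a point $b\in B$.
\begin{enumerate}
\item[(a)] Its only automorphisms are scalars, and its isomorphism class determines $b$.
\item[(b)] For fixed $E'$ and $L'$, the planes $U'$ that occur in modifications form a family of dimension at most $2e$.
\item[(c)] If $E'$ is stable, then all these planes lie in a subspace $L'^\perp\subset\Hom(S',E')$ of dimension $2+e$, which depends only on $E'$ and $L'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{eq:quotients} and Lemma \ref{lem:sections}(b) we have $\Hom(F,S[1])=U^*$. So $F=E'_{U'}$ determines its subobject $E$, and hence $y$ and $U$. An endomorphism of $F$ preserves $E$ and acts on it by a scalar, so it is that scalar, as $F$ is torsion-free. Finally $L'$ determines $L$.

(b) Inside $F$ we have $E'_{L'}=q^{-1}(S'[1]\otimes L')$, and restricting $p$ gives exact sequences
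\begin{gather}
0\to H_L\to E'_{L'}\to S[1]\otimes U/L\to0, \label{eq:middle} \\
0\to K_L\to E'_{L'}\to S[1]\otimes U\to0. \notag
\end{gather}
By \eqref{eq:up} we have $\Hom(S,H_L)=L^\perp/L$. The class of $H_L$ is $(2,0,0)$, so $\chi(S,H_L)=0$. Using Lemma \ref{lem:selfdual} and Serre duality we get
\begin{equation} \label{eq:e}
\hom(S',H_L)=\hom(H_L,S[1])=\ext^1(S,H_L)=\hom(S,H_L)=1+e.
\end{equation}
Thus $\Hom(E'_{L'},S[1])$ has dimension $2+e$ by \eqref{eq:middle}. The components of $p$ span a plane in it, and the Grassmannian of such planes has dimension $2e$. So it suffices to show that this plane determines $U'$.

The plane determines the subobject $K_L$. Because $p$ extends to $F$, it kills the line $U'/L'\subset\Hom(S',E'_{L'})$, which is therefore contained in $\Hom(S',K_L)$. But this space is isomorphic to $\Hom(E_L,S[1])$ by duality, so it is 1-dimensional by \eqref{eq:quotients}.

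(c) If $E'$ is stable then the isomorphism $E'\cong\DD E'$ is unique up to a scalar. So the dual of a generator of $L'$ is a map $f\colon E'\to S[1]$, well-defined up to a scalar, and we let $L'^\perp$ be the space of maps $S'\to E'$ killed by $f$. By Lemma \ref{lem:selfdual}, $f$ is the restriction to $E'$ of the map $F\to S[1]\otimes U/L$. Hence $U'\subset L'^\perp$, and \eqref{eq:middle} gives $L'^\perp/L'=\Hom(S',H_L)$. Now apply \eqref{eq:e}.
\end{proof}

\begin{proposition} \label{prop:stable}
For general $b\in B$, the object $E'$ is stable.
\end{proposition}
\begin{proof}
Suppose not. Since $E'$ is torsion-free of rank 2 and degree 0, and rank-1 objects have odd degree, its Harder--Narasimhan filtration consists of a subobject $G$ of rank 1 and degree $d>0$. Lemma \ref{lem:selfdual} and Proposition \ref{prop:stability}(a) give $E'/G\cong\DD G$, so $G$ has class $(1,-1,d)$. The intersection $G\cap E$ has negative degree, and $G/(G\cap E)$ embeds in $S[1]\otimes U$, so $d$ is 1 or 3.

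Taking $G$ gives a rational map $B\dashrightarrow M(1,-1,d)$. The target has dimension 4 if $d=1$ and 8 if $d=3$. As $B$ is unirational, the symplectic form pulls back to zero, so the image has dimension at most 2, respectively 4.

We bound the fiber over a point $G$ of the image. Put $n=\hom(S',G)+\hom(S',\DD G)$. For $\varepsilon\in\Ext^1(\DD G,G)$ let $E'_\varepsilon$ be the corresponding extension, so $\hom(S',E'_\varepsilon)\le n$. Let $R$ be the constructible set of triples $(\varepsilon,L',U')$ such that $(E'_\varepsilon,L',U')$ is isomorphic to a modification. Lemma \ref{lem:recover}(b) gives
\[ \dim R\le\ext^1(\DD G,G)+(n-1)+2e. \]
The group $\Hom(\DD G,G)\rtimes\CC^*$ acts on $R$, through the isomorphisms between the objects $E'_\varepsilon$ that induce the identity on $\DD G$. By Lemma \ref{lem:recover}(a) the action is free, and our fiber injects into the set of orbits. Moreover $\Ext^2(\DD G,G)=\Hom(G,\DD G)^*=0$. So the fiber has dimension at most
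\[ \dim R-\hom(\DD G,G)-1\le([G],[\DD G])+n-2+2e. \]

If $d=1$ then $([G],[\DD G])=1$, and $n\le5+3$ by Lemma \ref{lem:sections}(a), so $\dim B\le2+(7+2e)$. If $d=3$ then $([G],[\DD G])=-3$ and $n\le7+2$, so $\dim B\le4+(4+2e)$. As $e\le1$, both bounds contradict $\dim B=11+e$.
\end{proof}

\section{The stable birational equivalence} \label{sec4}

We first locate the partner. The classes $\alpha'=(1,-1,-1)$ and $\beta'=(1,-1,1)$ span a second primitive copy $A_2'$ of $A_2$ in $N$, and
\[ \alpha'+\beta'=u'=u-4r,\qquad \alpha'-\beta'=\lambda. \]
All primitive embeddings of $A_2$ in the Mukai lattice are equivalent, and the period map for smooth cubic fourfolds omits only the divisors of discriminant 2 and 6 \cite{laza,loo}. So there is a smooth cubic $Y'\in\cC_{44}$ with a Hodge isometry $\tH(\cA_{Y'})\cong\tH(\cA)$ taking the classes $\alpha,\beta$ of $Y'$ to $\alpha',\beta'$. For very general special cubics, the existence of a Hodge isometry implies that they are Fourier--Mukai partners \cite[Thm.~1.5]{huy}.

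We check that $Y'\not\cong Y$. Otherwise some Hodge isometry $g$ of $\tH(\cA)$ would take $\alpha,\beta$ to $\alpha',\beta'$. On $N$ it would be the map $m\mapsto-m$, because the non-trivial isometry of $N\otimes\mathbb Q$ fixing $A_2$ sends $r$ to $-\frac83u-r\notin N$. Thus on $N^*/N$ it would negate $r/4$, which has order 4, and fix $c/11$, which has order 11. But the transcendental lattice has odd rank, so $g$ acts as $\pm1$ on it and hence on $N^*/N$, a contradiction. So $Y'$ is the partner named in the theorem.

By Proposition \ref{prop:stability}(c) and (ii), $M(u')$ is a holomorphic symplectic eightfold on which $\theta(\lambda)$ is ample up to sign. By (ii) and (iii) the same holds for the eightfold of $Y'$. The isometry above restricts to a Hodge isometry between their second cohomology groups, which after a change of sign preserves these ample classes. As it extends to the Mukai lattices, the Torelli theorem \cite[Thms.~1.3, 9.8]{mar_survey} shows that it is induced by an isomorphism.

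The duality $\DD$ induces an involution $\tau$ of $M(u')$. By Serre duality $\tau^*\theta(w)=-\theta(\DD w)$, so $\tau$ fixes the polarization and acts as $-1$ on its orthogonal complement. An automorphism of a manifold of $\mathrm{K3}^{[n]}$-type is determined by its action on $H^2$, so $\tau$ is the involution of the eightfold of $Y'$ studied in \cite{fmos1,fmos2}. It is proved there that the fixed locus has exactly two components: the cubic $Y'$, and a fourfold of general type.

We can now prove the theorem. By Lemma \ref{lem:sections}(b), the lines in the spaces $\Hom(S',E')$ form a $\PP^7$-bundle $\Pi$ over the fixed locus of $\tau$, and $\dim\Pi=11$. By Lemma \ref{lem:selfdual} and Proposition \ref{prop:stable}, we have a rational map
\[ B\dashrightarrow\Pi,\qquad b\mapsto(E',L'). \]
By Lemma \ref{lem:recover}(a) and (c), taking $U'/L'$ lifts this to an injective map from an open subset of $B$ to the $\PP^e$-bundle of lines in $L'^\perp/L'$ over the image. Since $\dim B=11+e$, the image is dense in a component of $\Pi$, and $B$ is birational to the product of this component with $\PP^e$. As $B$ is unirational, the component lies over $Y'$. The Brauer group of $Y'$ is trivial, so $B$ is birational to $Y'\times\PP^{7+e}$. But $B$ is also birational to $Y\times\PP^{7+e}$, and $e\le1$. This proves the theorem.
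\vspace\baselineskip

For the corollary we let the Hodge structure vary, keeping $N$ algebraic. The sublattices $A_2$ and $A_2'$ give two algebraic maps from an arithmetic quotient of the period domain of $N^\perp$ to the period space of cubic fourfolds. Birational equivalence specializes in smooth projective families \cite{kt}, so $Y\times\PP^8$ and $Y'\times\PP^8$ remain birational at every point where both periods come from smooth cubics.

Let $N_1=N\oplus\ZZ x$, where $x$ is orthogonal to $A_2$, and $x^2=-14$ and $(x,r)=-1$. Evaluating \eqref{eq:disc} on $ax+br$, first as it stands and then with $u'$ in place of $u$, we get the positive definite forms
\[ 42a^2+6ab+44b^2 \qquad\text{and}\qquad 50a^2+38ab+44b^2. \]
In particular $N_1$ is an even lattice of signature $(2,2)$, so the embedding of $N$ in the Mukai lattice extends to a primitive embedding of $N_1$. The Hodge structures with algebraic part $N_1$ are the very general members of an 18-dimensional family. For these, the discriminants of the Hassett divisors containing the periods of $Y$ and $Y'$ are the values of the two forms at primitive vectors. The minima of the forms are 42 and 44, so both cubics are smooth. The first lies in $\cC_{42}$, and is rational by Russo and Staglian\`o \cite{rs2}. The second, $X=Y'$, lies in $\cC_{44}\cap\cC_{50}$ and in no $\cC_d$ with $d<44$, and $X\times\PP^8$ is rational.

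\end{document}
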